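\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hel}{\mathsf{h}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Load}{\mathsf{Load}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Fetch}{\mathsf{Fetch}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\floatstyle{boxed}
\newfloat{Protocol}{H}{prt}
\newfloat{Problem}{H}{prb}

\title{Polynomial Cell-Probe Lower Bounds or\\ Doubly Efficient Private Information Retrieval}
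\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The highest cell-probe lower bound known for an explicit dynamic problem is $\Omega((\log n/\log\log n)^2)$, while the Multiphase Problem of \Patrascu~[STOC 2010] is believed to need polynomial time. We reduce the task of proving a polynomial bound to a question about private information retrieval (PIR). Any data structure for Multiphase Inner Product with time $t_u$ per insertion and $t_q$ per query yields an information-theoretic \emph{two-server} PIR scheme with polynomial storage, in which the servers together read only $t_ut_q\log^{O(1)}n$ cells. So either the problem needs polynomial time, or two servers suffice for PIR with subpolynomial work. The latter is not known for any fixed number of servers in this model, which was introduced by Beimel, Ishai and Malkin [CRYPTO 2000].

The data structure may be adaptive, nonlinear, randomized and amortized, and its preprocessing is unrestricted. The proof uses no epochs and extends to every predicate of large total influence. For Disjointness, and hence for dynamic reachability, we show that a deterministic polylogarithmic data structure would yield locally decodable erasure codes of quasi-linear length with polylogarithmically many queries.

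The reductions are unconditional. The lower bounds that follow from them are conditional, and we do not prove an unconditional $\omega(\log^2n)$ bound.
\end{abstract}

\section{Introduction}

In the cell-probe model \cite{Yao81}, a data structure lives in cells of $w=\Theta(\log n)$ bits and pays only for the cells it touches. Many dynamic problems are thought to need $n^{\Omega(1)}$ probes per operation, but the known lower bounds are far smaller. They rose from $\Omega(\log n/\log\log n)$ \cite{FS89} to $\Omega(\log n)$ \cite{PD06}, and then to $\Omega((\log n/\log\log n)^2)$ for queries with word-size answers \cite{Lar12}. For one-bit answers, Larsen, Weinstein and Yu \cite{LWY20} reached $\widetilde\Omega(\log^{1.5}n)$, and Ko \cite{Ko26a} reached $\Omega((\log n/\log\log n)^2)$.

Ko argues that this is where the Chronogram method stops, and Kouck\'y, Loff, Molli and Saks \cite{KLMS26} place a natural-proofs barrier at the same point. The usual conditional lower bounds do not help beyond it. They start from hypotheses about running time, so they say nothing about a model in which computation is free. Moreover, the 3SUM hypothesis, from which \Patrascu~\cite{Pat10} derived the hardness of the Multiphase Problem, has been refuted \cite{AVW26}.

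This paper derives polynomial lower bounds in the unrestricted cell-probe model from a static, information-theoretic statement. The statement is that two servers cannot answer a private query while reading only a subpolynomial part of a polynomial-size table.

\subsection{Our Contribution}

We study the following problem, for $n\le m\le n^{O(1)}$.

\begin{Problem}
\begin{itemize}
\item Sets $S_1,\dots,S_m\subseteq[n]$ are preprocessed, at no cost.
\item A set $X\subseteq[n]$, initially empty, receives insertions, at a cost of $t_u$ probes each.
\item At any moment, a query $q\in[m]$ may ask for $f(S_q,X)$, at a cost of $t_q$ probes.
\end{itemize}
\caption{Multiphase Problem for $f$}\label{prob:multi}
\end{Problem}

For \emph{Inner Product}, $f(S,X)=|S\cap X|\bmod 2$. For \emph{Disjointness}, $f$ says whether $S\cap X=\emptyset$. This is the insertion version used in \cite{Ko26c,Ko26d}, and it suffices for reductions to dynamic problems. \Patrascu's original version allows $nt_u$ probes in the second phase however small $X$ is. Our first theorem does not cover that version.

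On the other side of the reduction is PIR with preprocessing \cite{BIM00}. We allow interaction and negligible error.

\begin{definition}[Two-server PIR]\label{def:pir}
A scheme for $K$ bits with \emph{storage} $s$ and \emph{work} $W$ has a randomized encoder, which maps a database $D\in\{0,1\}^K$ to an array of $s$ cells of $O(\log K)$ bits. Two servers hold the same array. A user, who has only an index $i\in[K]$ and private coins, adaptively reads at most $W$ cells, each from one of the servers. We require:
\begin{itemize}
\item \emph{Correctness.} For all $D$ and $i$, the user outputs $D_i$ with probability at least $1-2^{-\log^2K}$.
\item \emph{Privacy.} For every array that the encoder can produce, each server, and any two indices, the two distributions of the address sequence sent to that server are within total variation distance $2^{-\log^2K}$.
\end{itemize}
\end{definition}

In particular, the servers have no secrets from each other, and the user holds no hint about the database. Our main theorem is the following.

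\begin{theorem}\label{thm:main}
Fix $\eta\in(0,1)$. Suppose that Multiphase Inner Product has a randomized data structure with error at most $1/3$, amortized insertion time $t_u\ge1$ and expected query time $t_q\ge1$. Then there is a two-server PIR scheme for $\lfloor n^{1-\eta}\rfloor$ bits with storage $n^{O(1)}$ and work
$$t_u\cdot t_q\cdot\log^{O(1)}n .$$
\end{theorem}

Every two-server scheme with polynomial storage that we know of has polynomial work. The following hypothesis says that this is necessary.

\begin{hypothesis}\label{hyp:pir}
For every constant $a$ there is $\delta>0$ such that, for all large $K$, every two-server PIR scheme for $K$ bits with storage at most $K^a$ has work at least $K^\delta$.
\end{hypothesis}

\begin{corollary}\label{cor:poly}
Under Hypothesis~\ref{hyp:pir}, Multiphase Inner Product requires $\max\{t_u,t_q\}\ge n^{\Omega(1)}$. Moreover, there is $\delta'>0$ such that for all $k,t_u\le n^{\delta'}$, even a data structure that only handles $|X|\le k$ has
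$$t_q\ge k/\log^{O(1)}n .$$
\end{corollary}

The second bound is tight up to the polylogarithmic factor, since keeping $X$ as a list gives $t_u=O(1)$ and $t_q=O(k)$.

\paragraph{General Lifting Theorem}
The proof uses only that parity depends strongly on each of its inputs. If parity is replaced by any $g:\{0,1\}^k\to\{0,1\}$, the second bound holds with the total influence of $g$ in place of $k$. For Majority this gives $\sqrt k/\log^{O(1)}n$. The precise statement is Theorem~\ref{thm:lifting}.

\paragraph{Disjointness}
The OR function has small total influence, so Disjointness needs a different reduction. Let $\kappa(K)$ be the least integer $\kappa$ for which there is a code $\{0,1\}^K\to\{0,1\}^N$ with $N\le\kappa K$ and the following property. After any $N/\kappa$ positions are erased, a randomized adaptive decoder recovers any requested message bit with probability $2/3$ by reading $\kappa$ positions.

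\begin{theorem}\label{thm:disj}
Every deterministic data structure for Multiphase Disjointness with $t_u,t_q\ge1$ satisfies
$$t_u\cdot t_q\cdot w\ \ge\ \kappa\bigl(\lfloor n^{1/10}\rfloor\bigr)^{\Omega(1)} .$$
\end{theorem}

Known codes give $\kappa(K)\le2^{(\log K)^{1/2+o(1)}}$ \cite{KMRS17}, and it is open whether $\kappa(K)$ is polylogarithmic. If it is not, then no deterministic data structure for Disjointness is polylogarithmic. If the exponent $1/2$ is optimal, then $\max\{t_u,t_q\}\ge2^{(\log n)^{1/2-o(1)}}$.

\subsection{Applications}

The following consequences use standard reductions in the style of \cite{Pat10,Ko26a}. Time is worst case per operation.

\begin{corollary}
Under Hypothesis~\ref{hyp:pir}, each of the following problems requires $n^{\Omega(1)}$ probes:
\begin{enumerate}
\item maintaining the product of a fixed matrix and a changing vector over $\F_2$, with entry queries;
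\item reporting the parity of the number of paths between two vertices of a growing acyclic graph;
\item maintaining the parity of the number of triangles in a growing graph.
\end{enumerate}
Deterministic incremental reachability is not solvable with $\log^{O(1)}n$ probes unless $\kappa(K)=\log^{O(1)}K$.
\end{corollary}
\begin{proof}
The first problem is Multiphase Inner Product. For the others, build during preprocessing a graph with an edge from each $q\in[m]$ to each $a\in S_q$, and one extra vertex $v$. To insert $a$ into $X$, add the edge from $a$ to $v$. There are then exactly $|S_q\cap X|$ paths from $q$ to $v$. If directions are ignored and the query adds the edge $\{q,v\}$, there are exactly $|S_q\cap X|$ triangles.
\end{proof}

\subsection{Previous Works}

\subsubsection{The Multiphase Problem}

\Patrascu~\cite{Pat10} proposed attacking the problem through a three-party communication game. Polynomial bounds are known for restricted versions of this game and for restricted data structures, such as non-adaptive and semi-adaptive ones \cite{BL15,CEEP16,KW20,DL20}. For general data structures, Ko \cite{Ko26a} proved $\Omega((\log n/\log\log n)^2)$ for Inner Product. He extended the bound to Disjointness \cite{Ko26b}, to amortized time with bounded error \cite{Ko26c}, and to a sparse problem for which it is tight \cite{Ko26d}. The same bound has since been obtained for range parity \cite{RP26}. None of these results goes beyond the quadratic-logarithmic scale.

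\subsubsection{Private Retrieval and Local Decoding}

PIR was introduced by Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS98}. Beimel, Ishai and Malkin \cite{BIM00} added preprocessing, and obtained work $K^{1/2+\eps}$ with two servers and polynomial storage. Hypothesis~\ref{hyp:pir} is unproved, and two of its natural variants fail. Two servers can achieve $K^{o(1)}$ \emph{communication} \cite{DG16}. With \emph{computational} privacy, one server can achieve polylogarithmic work under the Ring-LWE assumption \cite{LMW23}. A reader who doubts the hypothesis can therefore read Theorem~\ref{thm:main} as a new route to constructing PIR.

The closest earlier reduction that we know is due to Dvir \cite{Dvi11}, who derived matrix rigidity from conjectured limits on locally correctable codes. Rigidity is tied to static \emph{linear} data structures \cite{DGW19}. Our reductions apply to dynamic data structures and assume no linearity.

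We borrow several ideas. Planting the desired index in a shifted random set comes from the offline/online PIR of Corrigan-Gibbs and Kogan \cite{CK20}, whose offline server does linear work. Our privacy estimate is a direct-sum argument with Hellinger distance, as in \cite{BJKS04}. Hiding a point on a random curve is standard in PIR \cite{BF90,CGKS98}, and Lemma~\ref{lem:amp} is a threshold form of indistinguishability amplification in the spirit of \cite{MPR07}. Section~\ref{sec:disj} builds on the link between smoothness and local decoding found by Katz and Trevisan \cite{KT00}.

\subsection{Technical Contribution: One Server for Each Phase}

\subsubsection{The Core Challenge}

A query makes few probes, so its addresses say little about $X$. The insertions make many probes, and their addresses may reveal $X$ completely. A communication argument that lets one player see both sets of addresses therefore has nothing left to work with. The insertions do have one weakness: they do not know the query.

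\subsubsection{Our Key Insight}

We send the two sets of addresses to two different servers. Take a table $E$ indexed by $\Z_N$, and let the sets $S_q$ be its cyclic shifts. After random elements $x_1,\dots,x_k$ are inserted, query $q$ returns
$$E(x_1+q)\oplus\dots\oplus E(x_k+q).$$
A user who wants $E(i)$ picks a random $j\in[k]$ and sets $q=i-x_j$. The first server may learn every $x_l$, but it knows nothing about $q$. The second server may learn $q$, but if $k\gg t_qw$ it learns almost nothing about $x_j$.

The user still needs the other $k-1$ terms of the sum. Asking the first server for them would reveal $q$. Asking the second would reveal every $x_l$ with $l\ne j$, and then one address depending on $x_1+\dots+x_k$ would reveal $x_j$.

It turns out that \emph{one decoy per term} is enough. The user asks the second server for each term together with a random dummy, in random order. This leaves one hidden bit per coordinate, and a short transcript says little about a typical one of these bits. The transcript therefore cannot distinguish $x_j$ from an independent random value, even given the pairs for all the other coordinates.

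\subsubsection{The Complete Argument}

\begin{enumerate}
\item \textbf{One retrieval (Section~\ref{sec:fetch}).} The procedure above reveals nothing to the first server, and little to the second on average over $i$.
\item \textbf{Amplification (Sections~\ref{sec:amp} and~\ref{sec:scheme}).} We let $E$ be a Reed--Muller encoding of the database and retrieve points along a random curve. This makes the leakage negligible for every index.
\end{enumerate}

\subsection{Why Are the Bounds Conditional?}

With a single server, information-theoretic PIR needs linear communication \cite{CGKS98}. Removing the first server would thus give an unconditional polynomial lower bound. The natural attempt is to perform its reads privately as well, by recursion, but the accounting goes the wrong way. The $k$ insertions cost $kt_u$ reads and contain only $O(k\log n)$ secret bits, while each query may expose $t_qw$ of those bits. We do not know how to close this gap.

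\section{Preliminaries}

\subsection{The Model}

Addresses fit in a cell, so memory has $2^w=n^{O(1)}$ cells. All state kept between operations is in memory. A randomized data structure uses independent coins in preprocessing and in each operation, and its error is measured on each fixed input and operation sequence. Amortized insertion time $t_u$ means that any $k$ insertions, starting from $X=\emptyset$, make at most $kt_u$ probes in expectation. Local computation is free, both for data structures and for the users and decoders built from them. Logarithms are base $2$ unless written $\ln$, and $n$ is sufficiently large.

For $g:\{0,1\}^k\to\{0,1\}$, coordinate $j$ is \emph{pivotal} for an assignment to the other coordinates if flipping it changes $g$. The \emph{total influence} $\Inf(g)$ is the sum over $j$ of the probability that $j$ is pivotal for a uniform assignment. Parity has total influence $k$.

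\subsection{Information Theory}

For distributions $P,Q$ on a finite set, let $\hel^2(P,Q)=1-\sum_z\sqrt{P(z)Q(z)}$.

\begin{fact}[See \cite{BJKS04}]\label{fact:hel}
\leavevmode
\begin{enumerate}
\item[(a)] $\|P-Q\|_1^2\le8\,\hel^2(P,Q)$.
\item[(b)] $\hel^2(\bigotimes_eP_e,\bigotimes_eQ_e)\le\sum_e\hel^2(P_e,Q_e)$.
\item[(c)] Applying the same function to samples of $P$ and $Q$ does not increase $\hel^2$. If $P$ and $Q$ are distributions on pairs with the same first marginal, then $\hel^2(P,Q)$ is the average of $\hel^2$ between their conditional distributions given the first component.
\item[(d)] If $\beta$ is a uniform bit and $Z$ has distribution $P_\beta$ given $\beta$, then $\hel^2(P_0,P_1)\le I(Z;\beta)$.
\item[(e)] If $\beta_1,\dots,\beta_k$ are independent, then $\sum_jI(Z;\beta_j)\le H(Z)$.
\end{enumerate}
\end{fact}

\begin{fact}[Chernoff--Hoeffding]\label{fact:chernoff}
Let $Y$ be a sum of $R$ independent $[0,1]$-valued variables, and let $\mu\ge\E Y$. Then $\Pr[Y\ge2\mu]\le e^{-\mu/3}$ and $\Pr[Y\le\E Y/2]\le e^{-\E Y/8}$. Also $\Pr[Y\ge\theta]\le2^{-\theta}$ for $\theta\ge6\mu$, and $\Pr[Y\ge\mu+\eps R]\le e^{-2\eps^2R}$ for $\eps>0$.
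\end{fact}

\section{Main Proof}

We first isolate what the proof needs from a data structure.

\begin{definition}[Shift structure]
Let $g:\{0,1\}^k\to\{0,1\}$. An \emph{$(N,g,r,t)$-shift structure} consists of three algorithms with independent coins. The first turns any table $E:\Z_N\to\{0,1\}$ into a \emph{memory image} of $2^w$ cells. Then $\Load(x)$, for $x\in\Z_N^k$, makes at most $r$ probes. Finally $\Eval(q)$, for $q\in\Z_N$, makes at most $t$ probes. For all $E,x,q$, the output of $\Eval(q)$ equals
$$g\bigl(E(x_1+q),\dots,E(x_k+q)\bigr)$$
with probability at least $0.55$. We take $r,t\ge1$.
\end{definition}

\begin{theorem}[Simulation Theorem]\label{thm:sim}
For every $\eta>0$ there is a constant $C$ such that, for every large $K$, there is $N\le K^{1+\eta}$ with the following property. Suppose that an $(N,g,r,t)$-shift structure exists, with $w=O(\log K)$ and
$$\Inf(g)\ge t\,w\log^CK .$$
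Then there is a two-server PIR scheme for $K$ bits with
$$\text{storage}\le(2^w+N)\cdot\frac{k}{\Inf(g)}\log^CK,\qquad
\text{work}\le(r+t+k)\cdot\frac{k}{\Inf(g)}\log^CK .$$
\end{theorem}

\subsection{One Retrieval}\label{sec:fetch}

Call the servers A and B. Both hold a table $E$ and the same memory image for it. We assume that $E$ is \emph{balanced}, meaning that exactly half of its entries are $1$.

\begin{Protocol}
\begin{enumerate}
\item Choose $j\in[k]$ and, for each $l\in[k]$, two elements $y_l^0,y_l^1\in\Z_N$ and a bit $\beta_l$, all uniformly and independently. Set $x_l=y_l^{\beta_l}$ for every $l$, and set $q=i-x_j$.
\item Run $\Load(x)$. Keep all writes locally, and read cells that have not been written from server A. Pad to exactly $r$ reads using address $0$.
\item Run $\Eval(q)$ with the same local writes, reading cells that have not been written from server B. Pad to exactly $t$ reads. Let $\Pi$ be the list of these $t$ addresses.
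\item For each $l\ne j$ in increasing order, read $E(y_l^0+q)$ and then $E(y_l^1+q)$ from server B.
\item The bits $E(x_l+q)$ for $l\ne j$ are now known. If $j$ is not pivotal for them, output $\bot$. Otherwise output the unique value of the $j$th input for which $g$ agrees with the answer of $\Eval$.
\end{enumerate}
\caption{$\Fetch(i)$, for $i\in\Z_N$}
\end{Protocol}

The protocol makes at most $r+t+2k$ reads. Write $\iota=\Inf(g)/k$.

\begin{claim}[Correctness]\label{cl:correct}
For every $i$, over the coins of the user and of preprocessing, $\Fetch(i)$ outputs $E(i)$ with probability at least $0.55\iota$, and the wrong bit with probability at most $0.45\iota$.
\end{claim}
\begin{proof}
Given $j$ and $q$, the positions $x_l+q$ for $l\ne j$ are independent and uniform. Since $E$ is balanced, the bits at these positions are independent and uniform too. So $j$ is pivotal with probability $\iota$. This event is determined by $(j,x)$. For every fixed $(j,x)$, the answer of $\Eval$ is correct with probability at least $0.55$. When $j$ is pivotal, the output equals $E(x_j+q)=E(i)$ exactly when that answer is correct.
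\end{proof}

\subsubsection{No Information for the First Server}

The vector $x$ is uniform whatever $i$ is, and $\Load$ does not receive $q$. Hence, for every fixed image, the distribution of the addresses sent to A does not depend on $i$.

\subsubsection{Small Information for the Second Server}

\begin{lemma}[Average Privacy]\label{lem:priv}
Fix any table and memory image. Let $V_i$ be the distribution of the addresses that $\Fetch(i)$ sends to B. For independent uniform $i,i'\in\Z_N$,
$$\E_{i,i'}\,\hel^2(V_i,V_{i'})\le\frac{tw}{k}.$$
\end{lemma}
\begin{proof}
Write $y$ for the list of all $k$ pairs $(y_l^0,y_l^1)$, and $y_{-j}$ for the list without the $j$th pair. For $a\in\Z_N$, let $P_{q,j,y_{-j}}(a)$ be the distribution of $\Pi$ in the following experiment. Set $x_j=a$, set $x_l=y_l^{\beta_l}$ for $l\ne j$ with independent uniform bits $\beta_l$, and run Steps 2 and 3 with query $q$.

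In $\Fetch(i)$, the element $x_j$ is uniform and independent of $j$, of $y_{-j}$ and of the bits $\beta_l$ with $l\ne j$. So the triple $(q,j,y_{-j})$ is uniform for every $i$. Given this triple, $x_j=i-q$ and the bits $\beta_l$ with $l\neq j$ are still uniform, so $\Pi$ has distribution $P_{q,j,y_{-j}}(i-q)$. The addresses sent to B are a function of $(q,j,y_{-j},\Pi)$. By Fact~\ref{fact:hel}(c),
$$\hel^2(V_i,V_{i'})\le\E_{q,j,y_{-j}}\,\hel^2\bigl(P_{q,j,y_{-j}}(i-q),\,P_{q,j,y_{-j}}(i'-q)\bigr).$$
For each $q$, the pair $(i-q,i'-q)$ is uniform when $i,i'$ are. Renaming it $(y_j^0,y_j^1)$ gives
\begin{equation}\label{eq:pairs}
\E_{i,i'}\,\hel^2(V_i,V_{i'})\le\E_{q,y}\;\frac1k\sum_{j=1}^k\hel^2\bigl(P_{q,j,y_{-j}}(y_j^0),\,P_{q,j,y_{-j}}(y_j^1)\bigr).
\end{equation}

Now fix $q$ and $y$. Choose all $k$ bits $\beta_l$ uniformly, set $x_l=y_l^{\beta_l}$, and run Steps 2 and 3 with query $q$ to obtain $\Pi$. This experiment does not involve $j$. For every $j$, the distribution of $\Pi$ given $\beta_j$ is $P_{q,j,y_{-j}}(y_j^{\beta_j})$. By Fact~\ref{fact:hel}(d) and (e), the sum in \eqref{eq:pairs} is at most
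$$\sum_{j=1}^kI(\Pi;\beta_j)\le H(\Pi)\le tw .\qedhere$$
\end{proof}

\subsection{Amplifying Privacy}\label{sec:amp}

Lemma~\ref{lem:priv} allows a few indices to be exposed completely. The next lemma removes this defect and also makes the error exponentially small.

\begin{lemma}\label{lem:amp}
Let $z_1,\dots,z_R$ be $\lambda$-wise independent and uniform on a finite set $\Omega$, where $1\le\lambda\le R$. For $e\in[R]$ and $z\in\Omega$, let $W_e(z)$ be a distribution on a finite set, and let $\overline W_e=\E_zW_e(z)$. If $\E_z\|W_e(z)-\overline W_e\|_1\le\eps$ for every $e$, then
$$\Bigl\|\,\E\bigotimes_{e=1}^RW_e(z_e)-\bigotimes_{e=1}^R\overline W_e\Bigr\|_1\le\binom R\lambda\eps^\lambda .$$
\end{lemma}
\begin{proof}
Put $\Delta_e=W_e(z_e)-\overline W_e$, so that $\E\Delta_e=0$. Expand $\bigotimes_e(\overline W_e+\Delta_e)$. There is one term for each $T\subseteq[R]$, with factor $\Delta_e$ for $e\in T$ and $\overline W_e$ for $e\notin T$. The term for $T=\emptyset$ is $\bigotimes_e\overline W_e$. If $0<|T|<\lambda$, the term has expectation zero by independence.

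Group the remaining sets $T$ according to the set $T_0$ of their $\lambda$ smallest elements. The terms of one group add up to a single tensor product. Its factor is $\Delta_e$ for $e\in T_0$, is $\overline W_e$ for the other $e<\max T_0$, and is $W_e(z_e)$ for $e>\max T_0$. Its $\ell_1$-norm is therefore $\prod_{e\in T_0}\|\Delta_e\|_1$. By $\lambda$-wise independence, this has expectation at most $\eps^\lambda$. There are $\binom R\lambda$ groups.
\end{proof}

\subsection{Proof of the Simulation Theorem}\label{sec:scheme}

\paragraph{Parameters}
Set
$$\lambda=\lceil\log^2K\rceil,\quad G=\lceil(\log K)^{8/\eta}\rceil,\quad v=\Bigl\lceil\frac{\log K}{\log G}\Bigr\rceil,\quad d=vG,\quad R=10d\lambda .$$
Let $\F$ be the field of size $2^b$, where $2^b$ is the least power of two larger than $R$. All of these quantities are at most $\log^{O(1)}K$, with an exponent that depends only on $\eta$. Let $N=2b|\F|^v$. For large $K$ we have $|\F|\le20vG\lambda\le G\log^4K\le G^{1+\eta/2}$ and $G^v\le KG$. Hence
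$$N\le2b\,(KG)^{1+\eta/2}\le K^{1+\eta}.$$
Finally, let $\rho=\lceil200\ln(10b)/\iota\rceil$. Since $\iota\le1$, we have $\rho\le201\ln(10b)\,k/\Inf(g)$.

\paragraph{Encoding}
Fix a set of $G$ field elements, and identify $[K]$ with a subset of the $v$th power of that set. By interpolation, there is a polynomial $P:\F^v\to\F$ of total degree at most $d$ with $P(i)=D_i$ for all $i\in[K]$.

Fix a bijection between $\Z_N$ and $\F^v\times[b]\times\{0,1\}$. Let $E(z,s,0)$ be the $s$th bit of $P(z)$, and let $E(z,s,1)$ be its complement. Then $E$ is balanced. The array consists of $E$ and $Rb\rho$ independently generated memory images for $E$.

\paragraph{Retrieval}
Fix distinct nonzero $\xi_1,\dots,\xi_R\in\F$. On index $i$, the user chooses independent uniform $a_1,\dots,a_\lambda\in\F^v$ and sets
$$\gamma(\xi)=i+a_1\xi+\dots+a_\lambda\xi^\lambda,\qquad z_e=\gamma(\xi_e).$$
By the invertibility of Vandermonde matrices, $z_1,\dots,z_R$ are uniform and $\lambda$-wise independent.

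For each $e\in[R]$ and $s\in[b]$, the user runs $\Fetch(z_e,s,0)$ a total of $\rho$ times and takes the majority of the outputs other than $\bot$. The $Rb\rho$ runs take place in a fixed order, each with fresh coins and its own memory image. This gives an estimate of each $P(z_e)$. The user finds a univariate polynomial of degree at most $d\lambda$ that agrees with the largest number of estimates, and outputs its value at $0$.

The bounds on storage and work follow by multiplying the cost of one run by $Rb\rho$, provided that $C$ is large enough.

\paragraph{Correctness}
Fix the curve $\gamma$. All runs are now independent. Give a run the score $Y=1$, $-1$ or $0$ according to whether it outputs the right bit, the wrong bit or $\bot$. By Claim~\ref{cl:correct},
$$\E\exp(-Y/10)\le1-0.55\iota\,(1-\exp(-0.1))+0.45\iota\,(\exp(0.1)-1)\le1-\frac{\iota}{200}.$$
So the $\rho$ scores for one bit have a nonpositive sum with probability at most $\exp(-\rho\iota/200)\le1/(10b)$. Each estimate of $P(z_e)$ is therefore wrong with probability at most $1/10$, independently over $e$.

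The polynomial $P\circ\gamma$ has degree at most $d\lambda=R/10$. It is the unique closest polynomial of such degree whenever fewer than $0.45R$ estimates are wrong. By Fact~\ref{fact:chernoff}, this fails with probability at most $\exp(-2\cdot0.35^2R)\le2^{-\lambda}$. Otherwise the output is $P(\gamma(0))=D_i$.

\paragraph{Privacy}
Fix the array. In every run, the addresses sent to A depend only on that run's image and fresh coins. So A's view has the same distribution for all $i$.

Let $W_e(z)$ be the distribution of the addresses sent to B during the $b\rho$ runs for the $e$th point, when $z_e=z$. Let $z,z'\in\F^v$ be independent and uniform. For each $s$, the pair of positions $((z,s,0),(z',s,0))$ is uniform on a subset of $\Z_N^2$ of density $(2b)^{-2}$. By Lemma~\ref{lem:priv} and the nonnegativity of $\hel^2$, one run contributes an expected squared distance of at most $4b^2tw/k$. Fact~\ref{fact:hel}(b) gives
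$$\E_{z,z'}\,\hel^2\bigl(W_e(z),W_e(z')\bigr)\le b\rho\cdot\frac{4b^2tw}{k}\le\frac{804\,b^3\ln(10b)\,tw}{\Inf(g)}\le\frac{804\,b^3\ln(10b)}{\log^CK}.$$
Choose $C$ so large that the right-hand side is at most $1/(8(60d)^2)$. By convexity and Fact~\ref{fact:hel}(a),
$$\E_z\|W_e(z)-\overline W_e\|_1\le\E_{z,z'}\|W_e(z)-W_e(z')\|_1\le\frac1{60d}.$$

B's entire view has distribution $\E\bigotimes_eW_e(z_e)$. By Lemma~\ref{lem:amp}, its $\ell_1$-distance from $\bigotimes_e\overline W_e$ is at most
$$\binom R\lambda(60d)^{-\lambda}\le\Bigl(\frac{3R}{60d\lambda}\Bigr)^\lambda=2^{-\lambda}.$$
The distribution $\bigotimes_e\overline W_e$ does not depend on $i$. Hence the views for any two indices are within $\ell_1$-distance $2\cdot2^{-\lambda}$, that is, within total variation distance $2^{-\lambda}$. This proves Theorem~\ref{thm:sim}.\qed

\subsection{From Data Structures to Shift Structures}

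\begin{claim}\label{cl:shift}
Let $N\le n$, and let $g$ be parity on $k$ bits. A data structure as in Theorem~\ref{thm:main}, even one that only handles $|X|\le k$, yields an $(N,g,\lceil20kt_u\rceil,\lceil20t_q\rceil)$-shift structure.
\end{claim}
\begin{proof}
Regard $\Z_N$ as a subset of $[n]$ and of $[m]$. Preprocess the sets $S_q=\{a\in\Z_N:E(a+q)=1\}$ for $q\in\Z_N$, and let all other sets be empty. $\Load(x)$ inserts, in increasing order, the elements that occur an odd number of times in $x$. $\Eval(q)$ runs query $q$. Then
$$|S_q\cap X|\equiv\sum_{l=1}^kE(x_l+q)\pmod2 .$$
Stop either algorithm if it would exceed its probe limit. By Markov's inequality, the untruncated execution exceeds each limit with probability at most $1/20$. The error is thus at most $1/3+1/10<0.45$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=\lfloor n^{1-\eta}\rfloor$, and take $C$ and $N$ from Theorem~\ref{thm:sim}. Then $N\le n^{1-\eta^2}\le n$. Put $t=\lceil20t_q\rceil$ and $k=\lceil tw\log^CK\rceil$. Parity on $k$ bits has total influence $k$, so Theorem~\ref{thm:sim} applies to the shift structure of Claim~\ref{cl:shift}. The storage is $(2^w+N)\log^CK=n^{O(1)}$, and the work is $O(kt_u)\log^CK=t_ut_q\log^{O(1)}n$.
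\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Take $\eta=1/2$ and $K=\lfloor\sqrt n\rfloor$. The storage above is at most $K^a$, where $a$ depends only on the constant in $w=\Theta(\log n)$. Let $\delta$ be given by Hypothesis~\ref{hyp:pir}. Then $t_ut_q\log^{O(1)}n\ge K^\delta$, which is the first statement.

For the second, let $\delta'=\delta/5$, and suppose that $k\ge\lceil20t_q\rceil w\log^CK$. Claim~\ref{cl:shift} and Theorem~\ref{thm:sim} then give work $O(kt_u)\log^CK\le n^{2\delta/5+o(1)}<K^\delta$, a contradiction.
\end{proof}

\section{Disjointness and Locally Decodable Codes}\label{sec:disj}

We now prove Theorem~\ref{thm:disj}. Here the sets $S_q$ are fixed and the message is placed in $X$. An answer ``disjoint'' proves that none of the $k$ elements of a query set lies in $X$. If the query makes far fewer than $k$ probes, then those probes cannot be tailored to a typical one of these elements. We show that, as a result, a few erasures cannot destroy most proofs for a typical element.

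\paragraph{Parameters}
Let $K=\lfloor n^{1/10}\rfloor$, $t=\lceil t_q\rceil$ and $\tau=t_ut_qw$. Repeating the message $3K$ times shows that $\kappa(K)\le3K$, so we may assume $\tau\le K^{1/4}$. Set
$$\Lambda=\lceil\log K\rceil,\qquad c=4\Lambda,\qquad t'=t(\Lambda+1),\qquad k=100ct',\qquad u=100kK,$$
$$\theta=\lceil6(t+t_u)\rceil+5\Lambda,\qquad L=\Bigl\lfloor\frac{2^\Lambda}{400k\theta}\Bigr\rfloor .$$
Then $k,\theta\le\tau^{O(1)}$, $u\le K^2$ and $L\ge K/\tau^{O(1)}$. Our code will tolerate $L$ erasures. We may assume that a query only reads, and that it reads each cell at most once.

\subsection{The Query Sets}

\begin{claim}\label{cl:sets}
There are sequences $T_q\in[u]^k$, for $q\in[u^4]$, with the following properties.
\begin{enumerate}
\item[(a)] For uniform $(q,l)\in[u^4]\times[k]$ and every $a\in[u]$, we have $1/(2u)\le\Pr[T_q(l)=a]\le2/u$.
\item[(b)] For every $H\subseteq[u]$ with $|H|\le u/(2k)$, at most $2u^2$ of the sequences have $c$ or more entries in $H$.
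\end{enumerate}
\end{claim}
\begin{proof}
Choose all entries independently and uniformly. Each element occurs $u^3k$ times in expectation, so (a) holds with probability $1-o(1)$ by Fact~\ref{fact:chernoff}. For a fixed $H$ as in (b), a sequence has $c$ or more entries in $H$ with probability at most $(k|H|/u)^c\le2^{-c}\le u^{-2}$. So (b) fails for $H$ with probability at most $\exp(-u^2/3)$, and there are at most $2^u$ sets $H$.
\end{proof}

Since $u^4\le K^8\le n\le m$, we can let $S_q$ be the set of entries of $T_q$ for $q\le u^4$, and let the other sets be empty. The preprocessed memory is now fixed, and we build it into the decoder. A \emph{random query} means a uniform $q\in[u^4]$.

\subsection{Spreading the Probes}

Let $X\subseteq[u]$ have size $K$, and insert its elements in increasing order. This writes at most $Kt_u$ cells. Let $p(\alpha)$ be the probability that a random query then probes address $\alpha$, so that $\sum_\alpha p(\alpha)\le t$. For $h=0,\dots,\Lambda$, let $A_h=\{\alpha:p(\alpha)\ge2^{-h}\}$, and add all written cells to $A_\Lambda$. Then $|A_h|\le(t+t_u)2^h$.

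Let $\psi=(\psi_0,\dots,\psi_\Lambda)$, where $\psi_h$ maps addresses to $[2^h]$. \emph{Bucket} $(h,y)$ lists the address and current content of every $\alpha\in A_h$ with $\psi_h(\alpha)=y$. The word $C(X,\psi)$ consists of $2^{\Lambda-h}$ copies of each bucket $(h,y)$. We call each copy a \emph{symbol}. There are $Z=(\Lambda+1)2^\Lambda$ symbols.

To simulate a probe to $\alpha$, go through $h=0,1,\dots,\Lambda$, read a uniformly random copy of bucket $(h,\psi_h(\alpha))$, and stop as soon as $\alpha$ is found. If it is never found, then it was never written, and its preprocessed content is correct. This simulates any query exactly while reading at most $t'$ symbols.

Call $\psi$ \emph{good for $X$} if every bucket has at most $\theta$ entries, and the simulation of a random query reads each symbol with probability at most $2\theta/2^\Lambda$.

\begin{claim}\label{cl:hash}
For every $X$, a uniformly random $\psi$ is good with probability at least $1-8K^{-4}$.
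\end{claim}
\begin{proof}
The size of bucket $(h,y)$ is a sum of independent indicators, with mean at most $t+t_u$. An address is looked up at level $h$ only if $p(\alpha)\le2^{1-h}$. Let $Y_{h,y}$ be the sum of $2^{h-1}p(\alpha)$ over all $\alpha$ with $p(\alpha)\le2^{1-h}$ and $\psi_h(\alpha)=y$. This is a sum of independent $[0,1]$-valued variables, with mean at most $t/2$.

By Fact~\ref{fact:chernoff}, each of these two sums exceeds $\theta$ with probability at most $2^{-\theta}\le K^{-5}$. There are fewer than $4K$ buckets. If no sum exceeds $\theta$, then a given copy of bucket $(h,y)$ is read with probability at most $2^{1-h}Y_{h,y}\cdot2^{h-\Lambda}\le2\theta/2^\Lambda$.
\end{proof}

\subsection{Most Non-Elements Survive Every Erasure Pattern}

To \emph{test} an element $a\in[u]$, choose a uniform pair $(q,l)$ with $T_q(l)=a$ and simulate query $q$. The test \emph{succeeds} if the simulation meets no erased symbol and answers ``disjoint''. It never succeeds for $a\in X$. Call $a\notin X$ \emph{protected} if, for every set of at most $L$ erased symbols, its test succeeds with probability at least $1/2$.

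\begin{lemma}\label{lem:protected}
If $\psi$ is good for $X$, then at most $u/5$ elements of $[u]\setminus X$ are unprotected.
\end{lemma}
\begin{proof}
Let $J$ be the set of unprotected elements of $[u]\setminus X$. For each $a\in J$, fix a set $\cE_a$ of at most $L$ symbols whose erasure makes the test fail with probability greater than $1/2$.

Choose $(q,l)$ uniformly and simulate query $q$ with no erasures. Let $a=T_q(l)$. Let $F$ be the event that $a\in J$ and that either $S_q$ meets $X$ or the simulation reads a symbol of $\cE_a$. By Claim~\ref{cl:sets}(a),
$$\Pr[F]\ge\frac{|J|}{4u}.$$

For a symbol $s$, let $H_s=\{a\in J:s\in\cE_a\}$. Call $s$ \emph{popular} if $|H_s|>u/(2k)$. Since $\sum_s|H_s|\le uL$, at most $2kL$ symbols are popular. Consider three events.
\begin{enumerate}
\item $S_q$ meets $X$. By Claim~\ref{cl:sets}(a), this has probability at most $2kK/u=1/50$.
\item The simulation reads a popular symbol. Since $\psi$ is good, this has probability at most $2kL\cdot2\theta/2^\Lambda\le1/100$.
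\item For some symbol $s$ that is not popular, $T_q$ has $c$ or more entries in $H_s$. By Claim~\ref{cl:sets}(b), this has probability at most $2Z/u^2\le1/200$.
\end{enumerate}
These events and the simulation are independent of $l$. If none of the events occurs, then $F$ requires $T_q(l)\in H_s$ for one of the at most $t'$ symbols $s$ that were read. This holds for at most $ct'=k/100$ values of $l$. Therefore
$$\Pr[F]\le\frac1{50}+\frac1{100}+\frac1{200}+\frac1{100}<\frac1{20},$$
and so $|J|\le u/5$.
\end{proof}

\subsection{The Code}

\begin{proof}[Proof of Theorem~\ref{thm:disj}]
A \emph{seed} is a pair $(\phi,\psi)$, where $\phi:[K]\times\{0,1\}\to[u]$ is injective. It encodes a message $D\in\{0,1\}^K$ as $C(X,\psi)$ with $X=\{\phi(i,D_i):i\in[K]\}$. To decode bit $i$, test $\phi(i,0)$ and $\phi(i,1)$ twice each. If a test of $\phi(i,\beta)$ succeeds, output $1-\beta$. An output is never wrong. If $\phi(i,1-D_i)$ is protected, there is an output with probability at least $3/4$ under any $L$ erased symbols.

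Fix $D$ and $i$, and choose a uniform seed. Given $X$ and $\psi$, the element $\phi(i,1-D_i)$ is uniform in $[u]\setminus X$, a set of size at least $0.99u$. By Lemma~\ref{lem:protected}, the probability that $\psi$ is good and this element is unprotected is at most $1/4$.

A \emph{pack} is a list of $\Lambda+1$ seeds. It \emph{works for $D$} if each of its seeds has $\psi$ good for the corresponding $X$, and if for each $i$ the element $\phi(i,1-D_i)$ is protected under at least one seed. By Claim~\ref{cl:hash}, a pack of independent uniform seeds fails to work for $D$ with probability at most
$$8(\Lambda+1)K^{-4}+K\cdot4^{-(\Lambda+1)}\le\frac12 .$$
By a union bound over the $2^K$ messages, there is a fixed list of $K+1$ packs that contains a working pack for every $D$.

The codeword for $D$ consists of its $\Lambda+1$ encodings under the first working pack, followed by $2^\Lambda$ copies of the index of that pack. Each symbol is written as a string of fixed length $O(\theta w)$, and the decoder treats it as erased if any of its bits is. So $L$ erased bits affect at most $L$ symbols or copies of the index.

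The decoder reads a random copy of the index, which is damaged with probability at most $L/2^\Lambda\le1/400$. It then decodes bit $i$ under every seed of that pack. It returns $D_i$ with probability at least $3/4-1/400>2/3$.

The code has length $K\tau^{O(1)}$, tolerates $L\ge K/\tau^{O(1)}$ erasures, and is decoded with $\tau^{O(1)}$ bit reads. Hence $\kappa(K)\le\tau^{O(1)}$.
\end{proof}

\appendix

\section{Lifting Theorem}

Let $g:\{0,1\}^k\to\{0,1\}$ with $k\le\sqrt n$. Fix $k$ disjoint blocks of $[n]$, each of size $\lfloor\sqrt n\rfloor$. In the \emph{Multiphase Problem for $g$}, one element is inserted from each block. Query $q$ then asks for the value of $g$ on the $k$ bits that say whether the respective inserted elements lie in $S_q$.

\begin{theorem}[Lifting Theorem]\label{thm:lifting}
Under Hypothesis~\ref{hyp:pir}, there is $\delta'>0$ such that the following holds for all $k\le n^{\delta'}$ and all $g:\{0,1\}^k\to\{0,1\}$. Every data structure for the Multiphase Problem for $g$ with error at most $1/3$, amortized insertion time $1\le t_u\le n^{\delta'}$ and expected query time $t_q\ge1$ has
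$$t_q\ge\Inf(g)/\log^{O(1)}n .$$
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:sim} with $\eta=1$ and $K=\lfloor n^{1/4}\rfloor$, so that $N\le\lfloor\sqrt n\rfloor$. Identify part of block $l$ with $\{l\}\times\Z_N$. Given a table $E$, preprocess the sets $S_q=\{(l,a):E(a+q)=1\}$ for $q\in\Z_N$. Let $\Load(x)$ insert $(1,x_1),\dots,(k,x_k)$, and let $\Eval(q)$ run query $q$. Truncating as in Claim~\ref{cl:shift} gives an $(N,g,r,t)$-shift structure with $r=\lceil20kt_u\rceil$ and $t=\lceil20t_q\rceil$.

Suppose that $\Inf(g)\ge tw\log^CK$. Then $t\le k$ and $\Inf(g)\ge1$. Theorem~\ref{thm:sim} gives a PIR scheme with work $O(k^2t_u)\log^CK$ and storage at most $K^a$, where $a$ depends only on the constant in $w=\Theta(\log n)$. Let $\delta$ be given by Hypothesis~\ref{hyp:pir} for this $a$, and put $\delta'=\min\{1/2,\delta/13\}$. The work is then at most $n^{3\delta/13+o(1)}<K^\delta$, a contradiction. Hence $t>\Inf(g)/(w\log^CK)$.
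\end{proof}

\end{document}
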